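# Limit Laws for Non-Quadratic Matching Costs in Dimensions Three and Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting distribution of the optimal cost of matching two independent uniform samples on the flat torus, in dimensions three and four, when a pair costs the $p$-th power of its distance and $p>1$ is arbitrary. Earlier limit theorems in these dimensions require $p=2$. The centered cost is asymptotically a constant multiple of the Coulomb energy of the two samples. Its limit is a weighted series of centered chi-square variables in dimension three, and is Gaussian in dimension four. The constant is the effective resistivity of a random network formed by the contact sets of the dual inequalities. We also bound every moment of the edge length at the optimal order in all dimensions $d\ge3$, which removes the logarithmic factors from the best previous estimate.

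## 1. Introduction

This paper determines the fluctuations of the two-sample Wasserstein statistic under the null hypothesis, for costs other than the squared distance. Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent and uniform on $\mathbf R^d/\mathbf Z^d$, let $p>1$, and put
$$
\hat W_n=\frac1n\min_{\pi}\sum_{i=1}^n\operatorname{dist}(X_i,Y_{\pi(i)})^p,
$$
where $\pi$ ranges over permutations. The study of its mean goes back to Ajtai, Komlós, and Tusnády (1984), and the mean is of order $n^{-p/d}$ when $d\ge3$. The central limit theorems of del Barrio and Loubes (2019) and del Barrio, González-Sanz, and Loubes (2024) degenerate when the two populations coincide. The survey of del Barrio et al. (2025, Problem 3) asks for a nondegenerate null limit for strictly convex costs beyond dimension one.

For the quadratic cost on the torus, Feng and Mordant (2026) obtain limit laws in dimensions two to four, and Feng (2026) treats higher dimensions. That cost is special, because its optimality condition linearizes to the Poisson equation (Caracciolo et al., 2014; Ambrosio, Stra, and Trevisan, 2019). For $p\neq2$ the same approximation gives a nonlinear equation of $p$-Laplace type.

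We make three contributions. First, we obtain the limit law and the exact order of the variance for every $p>1$ when $d=3$ or $4$. Although the equation is nonlinear, the randomness of the points averages it into a linear one at large scales.

Second, we prove that all moments of the edge length have the order of the interpoint distance. A bound of this kind was conjectured by D'Achille, Mattesini, and Trevisan (2026). Goldman, Koch, and Trevisan (2026) proved it on the torus up to logarithmic factors.

Third, we show that in dimension three the test based on $\hat W_n$ has nontrivial power against $n^{-1/2}$ alternatives, and that its local power is the same for all $p>1$.

Our argument has some resemblance to the approach of Lee, Song, and Whang (2013) to functional inequalities. They reduce a statistic to its *contact sets*, classified by which inequalities bind, and obtain independence by passing to a Poisson sample. We use their term for the sets where the dual inequalities of the matching problem bind, and a Poisson process appears here as a local limit. Their theorems do not apply directly, since the number of inequalities grows here and the dependence has unbounded range. Borrowed ideas are credited where they are used.

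Section 2 describes the contact sets and explains the argument informally. Section 3 states the results, Section 4 treats power, and Section 5 concludes. All proofs are in the appendices.

## 2. General Overview

### 2.1. The Dual Inequalities

Assume $d\geq3$ and $n\ge2$. Except in Theorems 1 and 3 and Corollary 1, we dilate space by $L=n^{1/d}$. The points then lie in the torus $\mathbb T=\mathbf R^d/L\mathbf Z^d$ of volume $n$, and the total cost is $M_n=nL^p\hat W_n$. Functions on $\mathbb T$ are identified with periodic functions. We write $\langle g\rangle_B$ for the average of $g$ over $B$ and $\|\cdot\|$ for the norm of $L^2(\mathbb T)$. Constants $C,c>0$ do not depend on $n$.

Let $c_j(x)=\operatorname{dist}(x,Y_j)^p$. For $h\in\mathbf R^n$, the largest function satisfying the $n$ inequalities $\psi\le c_j+h_j$ is
$$
\psi(x)=\min_j\{c_j(x)+h_j\}.
$$
Unless stated otherwise, $h_j$ is the optimal cost of matching $X_1,\dots,X_{n-1}$ to $\{Y_k:k\ne j\}$, minus a common constant chosen so that $\int\psi=0$. Then
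$$
\psi(X_n)=M_n-\mathbf E[M_n\mid X_1,\dots,X_{n-1},Y]. \tag{2.1}
$$

### 2.2. Contact Sets

Call the periodic copies of the $Y_j$ *sites*. A copy $y$ of $Y_j$ *binds* at $x$ if $\psi(x)=|x-y|^p+h_j$. Two kinds of contact set matter:

- The *cell* $C_j$ is the set where exactly one site binds, a copy of $Y_j$. Its volume is $w_j$.
- The *facet* $\Gamma_{jk}$, $j\ne k$, is the set where exactly two sites bind, copies of $Y_j$ and $Y_k$. Its surface measure is $\sigma_{jk}$.

Let $Tx$ be a farthest binding site at $x$, and put $u(x)=x-Tx$. Thus $\nabla\psi=p|u|^{p-2}u$ almost everywhere. On $\Gamma_{jk}$ put $b_{jk}=\nabla c_j-\nabla c_k$. For $v\in\mathbf R^n$ write $V=\sum_jv_j1_{C_j}$, and define
$$
\mathcal E(v;B)=\sum_{j<k}(v_k-v_j)^2\int_B\frac{d\sigma_{jk}}{|b_{jk}|},\qquad m=\sum_{j<k}|b_{jk}|\,\sigma_{jk}.
$$
The form $\mathcal E(v)=\mathcal E(v;\mathbb T)$ is the energy of an electrical network whose nodes are the cells. The distributional gradient of $V$ is
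$$
DV=\sum_{j<k}(v_k-v_j)\frac{b_{jk}}{|b_{jk}|}\,\sigma_{jk}, \tag{2.2}
$$
as verified in Appendix A. By Cauchy–Schwarz, for any vector field $J$,
$$
\int_B|J|\,d|DV|\le\mathcal E(v;B)^{1/2}\Big(\int_B|J|^2dm\Big)^{1/2}. \tag{2.3}
$$

Give $\mathcal H=\{v:\sum_jw_jv_j=0\}$ the norm $\mathcal E^{1/2}$, and define $\iota:\mathcal H\to L^2(\mathbb T)$ by $\iota v=V$. The Green operator of the network is $\mathcal G=\iota\iota^*$.

### 2.3. Heuristics

This subsection is informal. The cell volumes turn out to be normalized exponential variables, independent of $Y$. The response of $\psi$ to a change in these volumes is $-\mathcal G$. At large scales the network behaves like a uniform conductor, so that $\mathcal G\approx\theta(-\Delta)^{-1}$ for a constant $\theta$. Hence $\psi$ is close to $\theta$ times the electrostatic potential of charges $+1$ at the $X_i$ and $-1$ at the $Y_j$. When $d\le4$, large scales dominate the variance, and (2.1) then identifies $M_n-\mathbf EM_n$ with a multiple of the electrostatic energy.

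## 3. Asymptotics under the Null Hypothesis

We begin with the exact law of the contact volumes.

**Lemma 1.** *Let $\varrho$ be positive and continuous on $\mathbb T$ with $\int\varrho=n$, and let the $X_i$ be i.i.d. with density $\varrho/n$. For almost every $Y$, the vector $(\int_{C_j}\varrho)_{j\le n}$ is uniformly distributed on the simplex of positive vectors with sum $n$.*

This extends the classical law of uniform spacings. The proof uses a spanning tree formed by optimal matchings. Spanning trees in the assignment problem are studied by Caracciolo, Sicuro, and Sportiello (2026). We also recall a related change of variables in work of Mordant on assignments with independent costs.

**Theorem 1.** *Let $d\ge3$, $p>1$ and $0<q<\infty$. The optimal permutation $\pi$ on the unit torus satisfies*
$$
\mathbf E\operatorname{dist}(X_1,Y_{\pi(1)})^q\le C(d,p,q)\,n^{-q/d}.
$$

For a half-open coordinate cube $Q$, define a symmetric matrix $\Theta(Q)$ by
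$$
|Q|\;e\cdot\Theta(Q)e=\max_{v\in\mathbf R^n}\{2e\cdot DV(Q)-\mathcal E(v;Q)\},\qquad e\in\mathbf R^d. \tag{3.1}
$$
By (2.3), $0\le\Theta(Q)\le(m(Q)/|Q|)I$. By the symmetries of the cube, $\mathbf E\Theta(Q)$ is a multiple of $I$. Define $\theta=\theta(d,p)$ by
$$
\theta I=\lim_{k\to\infty}\lim_{n\to\infty}\mathbf E\,\Theta([0,2^k)^d). \tag{3.2}
$$

For nonzero $\xi\in(2\pi/L)\mathbf Z^d$, let $f_\xi$ be $\sqrt{2/n}\cos(\xi\cdot x)$ for one member of each pair $\pm\xi$, and $\sqrt{2/n}\sin(\xi\cdot x)$ for the other. Put
$$
G(x-y)=\sum_{|\xi|\le1}\frac{f_\xi(x)f_\xi(y)}{|\xi|^2},\qquad s_n^2=\sum_{|\xi|\le1}|\xi|^{-4},
$$
$$
U_n=\sum_{i<k}\{G(X_i-X_k)+G(Y_i-Y_k)\}-\sum_{i,j}G(X_i-Y_j).
$$
The terms of $U_n$ are centered and orthogonal, so $\operatorname{Var}U_n\sim2s_n^2$. Moreover $s_n^2\asymp L^4$ if $d=3$, and $s_n^2\sim n\log n/(32\pi^2)$ if $d=4$.

**Theorem 2.** *Let $d\in\{3,4\}$ and $p>1$. The limit (3.2) exists, $0<\theta<\infty$, and*
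$$
\operatorname{Var}(M_n-\theta U_n)=o(s_n^2).
$$

**Theorem 3.** *Let $p>1$, and let the $N_k$ be independent standard normal variables.*

*(i) If $d=3$, then*
$$
n^{(p+1)/3}(\hat W_n-\mathbf E\hat W_n)\ \xrightarrow{d}\ \theta\sum_{k\in\mathbf Z^3\setminus\{0\}}\frac{N_k^2-1}{4\pi^2|k|^2}.
$$

*(ii) If $d=4$, then*
$$
\frac{n^{(p+2)/4}}{\sqrt{\log n}}(\hat W_n-\mathbf E\hat W_n)\ \xrightarrow{d}\ N\Big(0,\frac{\theta^2}{16\pi^2}\Big).
$$

*In both cases the variances converge to the variance of the limit.*

When $p=2$, the maximum in (3.1) is attained facet by facet at $v_j=2e\cdot Y_j$, in local coordinates. This gives $\theta=2$, as the linearization predicts.

## 4. Power Properties

Consider the test that rejects when $\hat W_n$ exceeds its $(1-\alpha)$ quantile under the null hypothesis. Suppose that the $Y_j$ are uniform and the $X_i$ have density $1+g/\sqrt n$ on the unit torus, where $g$ is bounded and has mean zero. Let $g_k$ be the coefficients of $g$ in the real orthonormal Fourier basis.

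**Corollary 1.** *Let $d=3$ and $p>1$. The rejection probability converges to*
$$
P\Big\{\sum_{k\ne0}\frac{(N_k+g_k/\sqrt2)^2-1}{4\pi^2|k|^2}>z_\alpha\Big\},
$$
*where $z_\alpha$ is the $(1-\alpha)$ quantile of this series when $g=0$. The limit does not depend on $p$, and it exceeds $\alpha$ whenever $g\neq0$.*

## 5. Conclusions

In dimensions three and four, all strictly convex power costs have the same null fluctuations up to scale. Our results concern uniform samples of equal size on the torus. We do not treat $p=1$ or $d=2$, and we have no closed form for $\theta$ when $p\ne2$.

# Appendices

## Appendix A. Proofs of Theorems 1–3

We first prove Lemma 1, and deduce Theorem 1 from the deterministic Lemma B1. Lemma A1 bounds the fluctuations of $\psi$ through the Green operator, and Lemma A2 exchanges the cell volumes for the sample $X$. Theorem 2 follows from these two lemmas and the homogenization results of Appendix C. That appendix uses Lemma A1 but nothing that comes after it here.

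**Proof of Lemma 1.** Fix $Y$ such that three sites are collinear only when they are copies of one point. This holds almost surely. In Steps 1 and 2, $h$ is arbitrary.

*Step 1: Regularity.* Since $z\mapsto\nabla|z|^p$ is continuous and injective, two given sites tie on a $C^1$ hypersurface.

The closed set where three or more sites bind has zero $(d-1)$-dimensional measure. For three copies of one point, it lies in two distinct hyperplanes. For three non-collinear sites, the three gradients are linearly independent off the plane of the sites, so the set has codimension two there. Within that plane the set lies on a curve, because the normal to each hypersurface is parallel to the plane.

Such a null set contributes nothing to the derivatives of the bounded functions $V$ and $\nabla\psi$. The jump formulas on the hypersurfaces therefore give (2.2), and also $\Delta\psi\le p(p+d-2)|u|^{p-2}-m$. Ties between two copies of one point only add a negative term to $\Delta\psi$. Hence, for smooth $\varphi\ge0$,
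$$
\int\varphi\,dm\le C\int\varphi\,|u|^{p-2}+C\int|\nabla\varphi|\,|u|^{p-1}. \tag{A.1}
$$

The hypersurfaces vary continuously with $h$ and with the sites, by the implicit function theorem. The indicators of the facets converge off the null set. So the measures $\sigma_{jk}$, with any of the weights used above, vary continuously in the weak sense.

*Step 2: Volumes as coordinates.* Put $w_j(h)=\int_{C_j}\varrho$ and $\gamma_{jk}(h)=\int\varrho\,|b_{jk}|^{-1}d\sigma_{jk}$. By the coarea formula and Step 1, $w$ is $C^1$ with $\partial w_j/\partial h_k=\gamma_{jk}$ for $j\ne k$. Thus its Jacobian is $-\mathcal L$, where $\mathcal L$ is the graph Laplacian with weights $\gamma_{jk}$. This formula is familiar in semi-discrete transport (Kitagawa, Mérigot, and Thibert, 2019).

Let $\mathcal O=\{h:h_n=0,\ w_j(h)>0\text{ for all }j\}$. On $\mathcal O$ the graph is connected, since zero energy implies $DV=0$. So $w$ is a local diffeomorphism from $\mathcal O$ to the open simplex.

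The preimage of a point $w^0$ of that simplex is the set of maximizers of the concave coercive function $h\mapsto\int\varrho\psi-w^0\cdot h$. It is nonempty and convex. It is also discrete, so it is a single point. Hence $w$ is a diffeomorphism.

*Step 3: Counting trees.* Fix a spanning tree of $\{1,\dots,n\}$ with edges labelled $1,\dots,n-1$. Consider the event that, for some $h\in\mathcal O$, each $X_i$ lies on the facet of the $i$-th edge.

On this event, fix $r\le n$. Every matching of $X_1,\dots,X_{n-1}$ to $\{Y_j:j\ne r\}$ costs at least $\sum_{i<n}\psi(X_i)-\sum_{j\ne r}h_j$. Equality holds if we match each $X_i$ to the endpoint of its edge farther from $r$ in the tree. So $h$ equals the vector of Section 2.1 up to a constant. In particular, the events for different labelled trees are disjoint.

Apply the coarea formula in each $X_i$ to the difference $c_j-c_k$ along its edge. The $n-1$ levels are a unimodular linear function of $h$. Summing over labelled trees and using the matrix-tree theorem, we find that these events give $h$ the density
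$$
\frac{(n-1)!}{n^{n-1}}\sum_{\text{trees}}\prod_{\text{edges}}\gamma_{jk}(h)=\frac{(n-1)!}{n^{n-1}}\,\big|\det(\partial w_j/\partial h_k)_{j,k<n}\big|
$$
on $\mathcal O$. By Step 2, its image under $w$ is the uniform probability on the simplex. The events therefore have total probability one, and the lemma follows. ∎

From now on $\varrho=1$, except in the proof of Lemma A2. By Step 2, $\psi$ and $T$ are functions of $(Y,w)$. Define the $\frac12$-Lipschitz envelope
$$
\omega(x)=\max_z\{|u(z)|-|z-x|/2\}\ \ge|u(x)|.
$$

**Proof of Theorem 1.** We may assume $q>p+d$. Let $S$ be the map $T$ built from the same $(Y,w)$ with the exponent $q$ in place of $p$. By Lemma 1, the law of $(Y,w)$ is the same for both exponents.

For either exponent, the optimal permutation is almost surely unique and sends $X_n$ to its binding site. By exchangeability, $\mathbf E\int|Sx-x|^q$ is therefore the expected optimal matching cost for the exponent $q$. Goldman and Trevisan (2021, Theorem 1.1) show that on the cube of volume $n$ this cost, divided by $n$, has a finite limit for $d\ge3$ and $q\ge1$. The cost on the torus is no larger.

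Lemma B1 and translation invariance now give
$$
\sup_n\mathbf E\,\omega(0)^q<\infty\qquad\text{for every }q<\infty. \tag{A.2}
$$
The edge at $X_n$ has length $|u(X_n)|\le\omega(X_n)$, which proves the theorem. ∎

For $0<\delta<1/2$, put $\Lambda=\sum_jw_j^{-\delta}1_{C_j}$. Note that $\langle\Lambda^{1/\delta}\rangle_{\mathbb T}=1$. The value of $\delta$ is fixed in Lemma C1.

**Lemma A1.** *Let $f$ be continuous with mean zero, let $\beta\in\mathbf R$, and put $\tilde f=f\circ T-\langle f\circ T\rangle_{\mathbb T}$. Then*
$$
\mathbf E\Big(\int f\psi+\beta\int f\circ T\Big)^2\le C_\delta\,\mathbf E\|\Lambda(\mathcal Gf-\beta\tilde f)\|^2.
$$

*Proof.* Call the expression in parentheses $\Phi$. It has mean zero by translation invariance. Write $w_j=n\zeta_j/\sum_k\zeta_k$ with independent standard exponential $\zeta_j$. Let $\Phi_1$ be the value of $\Phi$ after deleting $(Y_1,\zeta_1)$ and rescaling the other volumes to sum to $n$. The Efron–Stein inequality gives $\mathbf E\Phi^2\le n\mathbf E(\Phi-\Phi_1)^2$.

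The variable $\tau=-(n-1)\log(1-w_1/n)$ is standard exponential. It is independent of $Y$ and of the ratios among $w_2,\dots,w_n$, and $\tau\wedge1\le w_1$. Hold $Y$ and these ratios fixed.

As $\tau\downarrow0$, the vector $h$ stays bounded, and any limit gives the first cell volume zero. Uniqueness in Step 2 above then shows that $\Phi\to\Phi_1$.

Let $v=\iota^*f$, so that $(\mathcal Lv)_j=\int_{C_j}f$. Since $dw=-\mathcal L\,dh$, we have $d\Phi=-\sum_j(v_j-\beta f(Y_j))\,dw_j$. Also $dw_j/d\tau=\frac n{n-1}(1\{j=1\}-w_j/n)$. Hence $d\Phi/d\tau$ is $-n/(n-1)$ times the value of $\mathcal Gf-\beta\tilde f$ on $C_1$.

Put $k(t)=(t\wedge1)^{1-2\delta}e^{-t/2}$. For any function $\varphi$, Cauchy–Schwarz gives $(\int_0^\tau\varphi)^2\le C_\delta e^{\tau/2}\int_0^\tau k\varphi^2$. By Fubini,
$$
\mathbf E\Big(\int_0^\tau\varphi\Big)^2\le C_\delta\,\mathbf E[(\tau\wedge1)^{1-2\delta}\varphi(\tau)^2].
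$$
Apply this to $\varphi=d\Phi/d\tau$ and use the exchangeability of the cells. ∎

**Lemma A2.** *Let $Z_\xi=\sum_{i<n}f_\xi(X_i)-\sum_jf_\xi(Y_j)$. Then $\mathbf E(\int f_\xi\circ T+Z_\xi)^2\le C|\xi|$.*

*Proof.* Write $f=f_\xi$. The sum equals $A+B$, where $A=\sum_j(w_j-1)f(Y_j)$ and $B=\sum_{i<n}f(X_i)$. Each has second moment at most one.

Let $\mathbf E_\epsilon$ denote expectation when $\varrho=1+\epsilon f$. By Lemma 1, $\mathbf E_\epsilon[\,|C_j|+\epsilon\int_{C_j}f\mid Y]=1$. Hence $\mathbf E_\epsilon A=-\epsilon\,\mathbf E_\epsilon\int f\,(f\circ T)$. Differentiating at $\epsilon=0$ gives $\mathbf EAB=-\mathbf E\int f\,(f\circ T)$. Therefore
$$
\mathbf E(A+B)^2\le2\mathbf E\int f\,(f-f\circ T)\le C|\xi|\,\mathbf E|u(0)|.\qquad∎
$$

**Proof of Theorem 2.** Lemmas C2 and C4 show that $\theta$ exists and lies in $(0,\infty)$.

Apply Lemma A1 with $f=f_\xi$ and $\beta=\theta|\xi|^{-2}$. By (A.2) and Hölder's inequality, $\mathbf E\|\Lambda(f_\xi-\tilde f_\xi)\|^2\le C|\xi|^2$. Lemmas A2 and C5 then give, for dyadic $\kappa\le1$,
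$$
\sum_{\kappa/2<|\xi|\le\kappa}\mathbf E\Big(\int f_\xi\psi-\frac{\theta Z_\xi}{|\xi|^2}\Big)^2\le C\{\varepsilon(\kappa)+\kappa\}\,n\kappa^{d-4}.
$$
Here $\varepsilon$ is bounded, does not depend on $n$, and tends to zero with $\kappa$. Since $d\le4$, the sum of the right side over dyadic $\kappa\in[2\pi/L,1]$ is $o(s_n^2)$. The frequencies $|\xi|>1$ contribute at most $\mathbf E\|\nabla\psi\|^2\le Cn=o(s_n^2)$ to $\mathbf E\|\psi\|^2$.

Thus $\psi_0=\sum_{|\xi|\le1}|\xi|^{-2}Z_\xi f_\xi$ satisfies $\mathbf E\|\psi-\theta\psi_0\|^2=o(s_n^2)$. Identity (2.1) also holds with $(\psi_0,U_n)$ in place of $(\psi,M_n)$.

We finish with the Efron–Stein linearization of del Barrio and Loubes (2019). All $2n$ points play symmetric roles, so
$$
\operatorname{Var}(M_n-\theta U_n)\le2n\,\mathbf E(\psi-\theta\psi_0)(X_n)^2=2\mathbf E\|\psi-\theta\psi_0\|^2.\qquad∎
$$

**Proof of Theorem 3.** By Theorem 2 it suffices to treat $U_n$.

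(i) We have
$$
U_n=\sum_{|\xi|\le1}\frac1{2|\xi|^2}\Big[\Big(\sum_i\{f_\xi(X_i)-f_\xi(Y_i)\}\Big)^2-\sum_i\{f_\xi(X_i)^2+f_\xi(Y_i)^2\}\Big].
$$
For finitely many $\xi=2\pi k/L$, the brackets converge jointly to $2(N_k^2-1)$. The terms with $|k|>K$ contribute variance at most $C/K$ to $U_n/L^2$. This proves (i).

(ii) Put $\eta_i=(X_i,Y_i)$. Up to the term $\sum_iG(X_i-Y_i)$, which has variance $s_n^2/n$, we have $U_n=\sum_{i<k}H(\eta_i,\eta_k)$. The kernel $H$ is symmetric, degenerate and uniformly bounded, with eigenvalues $\lambda_\xi=2/(n|\xi|^2)$.

By Hall (1984, Theorem 1), such a sum is asymptotically normal with variance $n^2\mathbf EH^2/2$ if
$$
\frac{\sum_\xi\lambda_\xi^4+n^{-1}\mathbf EH^4}{(\mathbf EH^2)^2}\to0.
$$
Here $\mathbf EH^2=4s_n^2/n^2$, $\sum_\xi\lambda_\xi^4\le Cn^{-2}$ and $\mathbf EH^4\le C\mathbf EH^2$. So the ratio is $O(1/\log n)$. ∎

**Proof of Corollary 1.** The likelihood ratios have bounded second moments, so the alternatives are contiguous to the null. The remainder in Theorem 2 and the tail of the series in the last proof therefore remain negligible in probability. Under the alternatives, the brackets converge jointly to $(\sqrt2N_k+g_k)^2-2$. The limit laws are continuous, and a noncentral chi-square variable strictly dominates a central one stochastically. ∎

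## Appendix B. Estimates for the Displacement

Integrating $|\nabla\psi|\le p\omega^{p-1}$ along a segment gives
$$
|\psi(x)-\psi(y)|\le2(\omega(y)+|x-y|/2)^p-2\omega(y)^p. \tag{B.1}
$$
Let $\psi^*(y)=\max_x\{\psi(x)-|x-y|^p\}$. Since $2^{1-p}<1$, (B.1) forces every maximizer to lie within $C\omega(y)$ of $y$. Hence
$$
0\le\psi^*-\psi\le C\omega^p,\qquad|\nabla\psi^*|\le C\omega^{p-1},\qquad\psi^*(Tx)=\psi(x)-|u(x)|^p. \tag{B.2}
$$
The last identity holds because $Tx$ binds at $x$.

We also need the following fact: for every $x$ there is $a\ge\omega(x)$ such that
$$
\langle|u|^{p-1}\rangle_{B(x,4a)}\ge c\,a^{p-1}. \tag{B.3}
$$
Indeed, let $z$ attain the maximum defining $\omega(x)$, and put $a=|u(z)|$. Then $|z-x|\le2a$ and $\omega(z)=a$. By (B.1), $\psi\ge\psi(z)-a^p/4$ on $B(z,ca)$. By the definition of $\psi$, $\psi\le\psi(z)-3a^p/4$ on $B(Tz,ca)$. The $L^1$ Poincaré inequality on $B(x,4a)$ gives (B.3).

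**Lemma B1.** *Let $q>p+d$. Let $S:\mathbf R^d\to\mathbf R^d$ commute with lattice translations and have the same image of Lebesgue measure as $T$. Put $D(x)=|Sx-x|$. Then*
$$
\int_{\mathbb T}\omega^q\le C(d,p,q)\int_{\mathbb T}D^q.
$$

Step 1 below is a compactness form of the harmonic approximation of Goldman and Otto (2020), which Koch (2024) extended to $p$-costs. Step 2 adapts the covering method of Caffarelli and Peral (1998).

Write $p'=p/(p-1)$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator. We use the following interior estimate (DiBenedetto, 1983; Lewis, 1983): if $\phi\in W^{1,p'}(B_2)$ solves $\operatorname{div}(|\nabla\phi|^{p'-2}\nabla\phi)=0$, then $\sup_{B_1}|\nabla\phi|^{p'}\le C\int_{B_2}|\nabla\phi|^{p'}$.

*Proof. Step 1.* We claim that there is $N_0=N_0(d,p)$ with the following property. For each $\epsilon>0$ there is $K$ such that, whenever $R\ge K\lambda$ and
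$$
\langle|u|^p\rangle_{B(x,r)}\le\lambda^p,\qquad\langle D^{p+d}\rangle_{B(x,r)}\le(\lambda/K)^{p+d}\qquad\text{for all }r\ge R, \tag{B.4}
$$
we have
$$
\langle(|u|^p-N_0\lambda^p)_+\rangle_{B(x,R)}\le\epsilon\lambda^p. \tag{B.5}
$$

Consider any sequence of configurations satisfying the hypotheses with $K\to\infty$. After a translation and a dilation, $x=0$, $R=1$ and $\lambda\to0$. By (B.3), $\omega^{p-1}\le C\mathcal M|u|^{p-1}$. The maximal theorem in $L^{p'}$ and (B.4) give $\int_{B_8}\omega^p\le C\lambda^p$. Since $\omega$ is Lipschitz, it tends to zero uniformly on $B_8$.

Normalize $\psi$ to have mean zero on $B_8$. Along a subsequence, $u/\lambda\rightharpoonup U$ in $L^p(B_8)$. Also $\psi/\lambda^{p-1}\to\phi$, weakly in $W^{1,p'}(B_8)$ and strongly in $L^{p'}(B_8)$.

Let $\chi\in C_c^\infty(B_4)$. We show that
$$
\int(\chi\circ T-\chi)=o(\lambda),\qquad\int\{(\chi\psi^*)\circ T-\chi\psi^*\}=o(\lambda^p). \tag{B.6}
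$$
In both integrals we may replace $T$ by $S$. On $B_8$ the integrands are then bounded by $CD$ and by $CD\{(\omega+D)^{p-1}+|\psi^*|\}$, respectively, and Hölder's inequality gives the stated orders. Outside $B_8$ they are bounded, and they vanish unless $D(x)\ge|x|/2$. By (B.4) on dyadic annuli, that set has volume $O((\lambda/K)^{p+d})$. This proves (B.6).

Since $|u(x)|\le2\omega(Tx)$, the displacement tends to zero uniformly on the set where $x$ or $Tx$ lies in $B_4$. The first part of (B.6) therefore gives $\operatorname{div}U=0$ in $B_4$. By (B.2), the second part reads
$$
\int\chi(\psi^*-\psi)+\int(\chi\circ T)|u|^p=\int(\chi\circ T-\chi)\psi+o(\lambda^p).
$$
Take $\chi\ge0$ with $\chi=1$ on $B_2$, and divide by $\lambda^p$. The right side converges to
$$
-\int\phi\,U\cdot\nabla\chi=\int\chi\,U\cdot\nabla\phi.
$$
The second term on the left has lower limit at least $\int\chi|U|^p$.

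For the first term, use $\psi^*(y)\ge\psi(y+\lambda z)-\lambda^p|z|^p$ with $z$ a piecewise constant function of $y$. It follows that its lower limit is at least $\int\chi\sup_z\{z\cdot\nabla\phi-|z|^p\}$.

The two lower bounds sum to at least $\int\chi\,U\cdot\nabla\phi$, so equality holds throughout. Hence $\nabla\phi=p|U|^{p-2}U$ on $B_2$, and $\int\chi|u/\lambda|^p\to\int\chi|U|^p$. By uniform convexity, $u/\lambda\to U$ strongly in $L^p(B_2)$.

Since $\operatorname{div}U=0$, the interior estimate applies to $\phi$ and gives $|U|^p\le N_0$ on $B_1$. Thus (B.5) holds eventually along the subsequence, which proves the claim.

*Step 2.* Define
$$
E(\lambda)=\Big\{x\in\mathbb T:\sup_{r\ge K\lambda}\langle|u|^p\rangle_{B(x,r)}>\lambda^p\Big\}.
$$
Put $\lambda_1=3^{d/p}\lambda$ and $N^p=3^d(N_0+2)$. Let $\lambda\ge\lambda_0=C\langle|u|^p\rangle_{\mathbb T}^{1/p}$, with $C$ so large that averages of $|u|^p$ over balls of radius at least $L/10$ are below $\lambda^p$.

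For $x\in E(N\lambda)$, let $B_x$ be the largest ball centered at $x$ on which the average of $|u|^p$ equals $\lambda_1^p$. Its radius exceeds $K\lambda_1$, and it contains a concentric ball on which the average exceeds $(N_0+2)\lambda_1^p$. Doubling the radius shows that $B_x\subset E(\lambda)$.

By Vitali's lemma, there are disjoint balls $B_i$ in this family such that each $B_x$ lies in some $5B_i$. There are two cases.

- If $5B_i$ satisfies (B.4) at level $\lambda_1$, then (B.5) and the weak $L^1$ maximal inequality show that the points $x\in E(N\lambda)$ with $B_x\subset5B_i$ have volume at most $C\epsilon|B_i|$.
- Otherwise $\mathcal M(D^{p+d})>c(\lambda/K)^{p+d}$ on $5B_i$.

Hence
$$
|E(N\lambda)|\le C\epsilon|E(\lambda)|+\big|\{\mathcal M(D^{p+d})>c(\lambda/K)^{p+d}\}\big|.
$$
Choose $\epsilon$ with $C\epsilon N^q\le1/2$, multiply by $\lambda^{q-1}$, and integrate. The integral of $\lambda^{q-1}|E(\lambda)|$ is finite because $u$ is bounded, so
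$$
\int_0^\infty\lambda^{q-1}|E(\lambda)|\,d\lambda\le Cn\lambda_0^q+C\int_{\mathbb T}D^q.
$$
By duality, $\int|u|^p\le\int D^p$, so $n\lambda_0^q\le C\int D^q$. Finally, (B.3) gives $\{\omega>C_K\lambda\}\subset E(\lambda)$. ∎

Two very close sites may be joined by a large conductance, so our test functions will treat them as one. Fix $r_0$ with $|B_{r_0}|=1/2$, and link $Y_j$ and $Y_k$ if their distance is at most $r_0$. Let $\hat Y_j$ be the point of smallest index in the cluster of $Y_j$. Define
$$
\ell(x)=1+\max_{j:\,x\in\overline C_j}\operatorname{diam}(\overline C_j\cup\{Y_j,\hat Y_j\}),\qquad\mu=\sum_{j<k}\operatorname{dist}(\hat Y_j,\hat Y_k)^2\frac{\sigma_{jk}}{|b_{jk}|}.
$$
If $F$ is $1$-Lipschitz and $v_j=F(\hat Y_j)$, then $\mathcal E(v;B)\le\mu(B)$.

**Lemma B2.** *For a unit cube $P$, the variables $\sup_P\ell$, $m(P)$ and $\mu(P)$ have moments of all orders bounded uniformly in $n$.*

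*Proof.* If $x\in\overline C_j$, then $\operatorname{dist}(x,Y_j)\le\omega(x)$. Since $\omega$ is $\frac12$-Lipschitz, $\overline C_j\cup\{Y_j\}$ has diameter at most $C\omega(x)$. The expected number of self-avoiding chains of $k$ links starting within distance $k$ of $P$ is at most $Ck^d2^{-k}$. With (A.2), this bounds $\sup_P\ell$.

By (A.1), $m(P)$ is at most $C(1+\sup_P\omega)^p$ plus $C$ times the number of sites within distance $2$ of $P$. The latter term covers the integrable singularities of $|u|^{p-2}$ when $p<2$.

Finally, $\big|\nabla|z|^p-\nabla|z'|^p\big|\ge c(|z|+|z'|)^{p-2}|z-z'|$. So $|b_{jk}|\ge c/(1+\omega)$ whenever $\hat Y_j\ne\hat Y_k$, and $\mu\le C\ell^2(1+\omega)^2m$. ∎

## Appendix C. Homogenization of the Contact Network

Lemma C1 gives bounds of the right order for $\mathcal G$. Lemma C2 identifies the Poisson limit of the contact sets. Lemmas C3 and C4 approximate $\mathcal Gf_\xi$ in energy, and Lemma C5 converts this into the norm required by Lemma A1.

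For a random finite-rank operator $A$, put $[A]_s=(\mathbf E\operatorname{tr}|A|^s)^{1/s}$. These norms satisfy Hölder's inequality. If $A$ has rank at most $k$, then $[A]_s\le k^{1/s-1/t}[A]_t$ for $s\le t$.

For a function $b$, a Fourier multiplier $a$ and $t\ge2$, we use the Kato–Seiler–Simon inequality
$$
\operatorname{tr}|b\,a(-i\nabla)|^t\le\langle|b|^t\rangle_{\mathbb T}\sum_\xi|a(\xi)|^t. \tag{C.1}
$$
It follows by interpolation between $t=2$ and $t=\infty$; see Simon (2005, Theorem 4.1).

For dyadic $\kappa\ge2\pi/L$, let $\Pi_\kappa$ project onto the frequencies $\kappa/2<|\xi|\le\kappa$. Its rank is at most $Cn_\kappa$, where $n_\kappa=n\kappa^d$.

**Lemma C1.** *There are $\delta>0$ and $s_0>2$ such that the following hold for $\kappa\le1$.*

*(i) If $1\le s<d$ and $\Pi$ is a random orthogonal projection in $\mathcal H$ of rank at most $Cn_\kappa$, then $[\Lambda\iota\Pi]_s\le C_sn_\kappa^{1/s}\kappa^{-1}$.*

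*(ii) $[\Lambda\mathcal G\Pi_\kappa]_{s_0}+[\Lambda(-\Delta)^{-1}\Pi_\kappa]_{s_0}\le Cn_\kappa^{1/s_0}\kappa^{-2}$.*

*Proof.* Put $W=|u|^{p-2}+|u|^{p-1}$. We have $P\{|u(0)|\le r\}\le Cr^d$ and $p-2>-1$. With (A.2), this gives $t_0>2d$ such that $\mathbf EW(0)^{t_0/2}\le C$. Choose $\delta$ so that $1/t:=1/t_0+\delta<1/(2d)$.

For now let $\kappa$ be any dyadic number. Take $f$ in the range of $\Pi_\kappa$ and put $J=\nabla(-\Delta)^{-1}f$. Then $\int fV=\int J\cdot DV$. By (2.3) and (A.1),
$$
\mathcal E(\iota^*f)\le\int|J|^2dm\le C\int W\{(1+\kappa)|J|^2+(1+\kappa)^{-1}|\nabla J|^2\}.
$$
Put $\beta_\kappa=(1+\kappa)^{1/2}/\kappa$. Then (C.1) and Hölder's inequality give
$$
[\iota^*\Pi_\kappa]_{t_0}\le Cn_\kappa^{1/t_0}\beta_\kappa,\qquad[\Lambda\Pi_\kappa]_{1/\delta}\le Cn_\kappa^\delta,\qquad[\Lambda\Pi_\kappa\iota]_t\le Cn_\kappa^{1/t}\beta_\kappa. \tag{C.2}
$$

The operator $\Lambda\Pi_{\kappa'}\iota\Pi$ has rank at most $C\min(n_\kappa,n_{\kappa'})$. Summing over dyadic $\kappa'$,
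$$
[\Lambda\iota\Pi]_s\le C\sum_{\kappa'\le\kappa}n_{\kappa'}^{1/s}\beta_{\kappa'}+Cn_\kappa^{1/s-1/t}\sum_{\kappa'>\kappa}n_{\kappa'}^{1/t}\beta_{\kappa'}.
$$
Both sums are dominated by the terms near $\kappa'=\kappa$, because $s<d$ and $t>2d$. This proves (i).

For (ii), let $\Pi$ project onto the range of $\iota^*\Pi_\kappa$, and write $\Lambda\mathcal G\Pi_\kappa=(\Lambda\iota\Pi)(\iota^*\Pi_\kappa)$. Since $d\ge3$, we can take $s<d$ with $1/s_0:=1/s+1/t_0<1/2$. Now apply (i) and (C.2). ∎

Lemma A1 with $\beta=0$ and Lemma C1(ii) give $\mathbf E\|\Pi_\kappa\psi\|^2\le Cn\kappa^{d-4}$ for $\kappa\le1$. By stationarity and (A.2),
$$
\mathbf E|\psi(x)-\psi(0)|^2\le C+C\sum_{\kappa\le1}\min(1,\kappa|x|)^2\kappa^{d-4}\le C(1+|x|). \tag{C.3}
$$

The next lemma is close in spirit to the uniqueness theorem of Huesmann and Sturm (2013).

**Lemma C2.** *For each $R>0$, the field $\Theta(z+[0,R)^d)$, $z\in R\mathbf Z^d$, converges in finite-dimensional distributions and in all moments to a stationary ergodic field. If $\theta_RI$ denotes the mean of the limit, then $\theta_{2R}\le\theta_R$. In particular, the limit (3.2) exists and is finite.*

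*Proof. Step 1: Subsequential limits.* In this proof normalize $\psi(0)=0$. The sites $y$, marked by their volumes $w_y$, converge locally to a unit Poisson process with standard exponential marks. Since $h_y=\psi^*(y)$, the bounds (A.2), (B.1) and (B.2) make $h$, $\psi$ and $\omega$ locally tight. They also show that
$$
|x-y|^p+h_y\ge\psi(x)+1\qquad\text{when }|x-y|\ge C(1+\omega(x)).
$$
Moreover, the cell of $y$ lies within $2\omega(y)$ of $y$.

Along a subsequence, realize the joint convergence almost surely. In the limit, $\psi$ is the locally finite minimum of the functions $|\cdot-y|^p+h_y$, and its cells have volumes $w_y$. The marked points, $\nabla\psi$ and $\omega$ are jointly stationary. The bounds (A.2), (B.1), (B.2) and (C.3) persist.

*Step 2: Uniqueness.* Couple two such limits so that they share the marked Poisson process and are conditionally independent given it. Mark the second limit with primes, and put $k=h'-h$. The stationary function
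$$
\Sigma(x)=k(Tx)-k(T'x)=\{|x-T'x|^p+h(T'x)-\psi(x)\}+\{|x-Tx|^p+h'(Tx)-\psi'(x)\}
$$
is a sum of two nonnegative terms.

Let $\chi_r=\chi(\cdot/r)$, where $\chi\ge0$ is a smooth bump supported in $B_1$. Since $T$ and $T'$ have the same image measure,
$$
\int\chi_r\Sigma=\int(\chi_r-\chi_r\circ T)\,k\circ T-\int(\chi_r-\chi_r\circ T')\,k\circ T'.
$$
By (B.2) and (C.3), $k(Tx)$ has root mean square $O((1+|x|)^{1/2})$. The root mean square of $\chi_r(x)-\chi_r(Tx)$ is $O(1/r)$, and it is $O(|x|^{-q})$ for every $q$ when $|x|>2r$. The same bounds hold for $T'$.

The right side therefore has mean $O(r^{d-1/2})$, so $\Sigma=0$ almost everywhere. Thus $T=T'$ almost everywhere. It follows that the limit law is unique, and that $\nabla\psi$ is a translation-covariant function of the marked Poisson process. In particular, it is ergodic under $R\mathbf Z^d$.

*Step 3: Continuity of $\Theta$.* By stationarity, the limiting facets almost surely give no mass to $\partial Q$. By Step 1 of the proof of Lemma 1, the finitely many coefficients in (3.1) converge.

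A facet with zero limiting area in $Q$ contributes at most $|e|^2m(\Gamma_{jk}\cap Q)\to0$, uniformly in $v$. Its contribution also tends to zero for each fixed $v$. The other facets have conductances bounded away from zero, so the maximum of their total contribution converges. Hence $\Theta(Q)$ converges, and Lemma B2 gives convergence of moments.

Finally, $|Q|\Theta(Q)$ is subadditive under partitions by (3.1), so $\theta_{2R}\le\theta_R$. ∎

The next argument follows the use of dual subadditive quantities by Armstrong and Smart (2016). Given a unit vector $e$ and a cube $Q$ with center $x_Q$, let $a_Q$ be a $1$-Lipschitz function on $\mathbb T$ that equals $e\cdot(x-x_Q)$ on $B(x_Q,L/4)$.

**Lemma C3.** *Let $\epsilon>0$. For all large dyadic $R$, and then all large $n$, the following holds for every unit vector $e$ and every cube $Q$ of side $R$. There is a random $\phi^Q\in\mathbf R^n$ such that $|\phi_j^Q|\le R$, $\phi_j^Q=0$ unless $\overline C_j\subset\operatorname{int}Q$, and*
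$$
\mathbf E\,\mathcal E\big(\theta a_Q(\hat Y)+\phi^Q;Q\big)\le(\theta+\epsilon)|Q|.
$$

*Proof.* Limits are taken as $n\to\infty$ and then $R\to\infty$. Let $v$ be a maximizer in (3.1), chosen linearly in $e$; this makes the estimates uniform in $e$. The first-order conditions give
$$
\mathcal E(v;Q)=|Q|\,e\cdot\Theta(Q)e,\qquad DV(Q)=|Q|\Theta(Q)e.
$$

*Step 1: $V$ is nearly affine.* Partition $Q$ into cubes $P$ of fixed dyadic side $r$, with maximizers $v^P$. Since the functional in (3.1) is quadratic,
$$
\sum_P\mathcal E(v-v^P;P)=\sum_P|P|\,e\cdot\Theta(P)e-|Q|\,e\cdot\Theta(Q)e.
$$
By (2.3) and Lemma B2,
$$
\limsup\frac1{|Q|}\mathbf E\sum_P\big|DV(P)-|P|\Theta(P)e\big|\le C(\theta_r-\theta)^{1/2},\qquad\mathbf E|DV|(Q)\le C|Q|.
$$

Take $x_Q=0$ and let $\zeta$ be continuous. Replace $\zeta(x/R)$ by a constant on each $P$, and apply Lemma C2 and the mean ergodic theorem to the matrices $\Theta(P)$. Then let $r\to\infty$. This gives
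$$
\frac1{|Q|}\int_Q\zeta(x/R)\,(DV-\theta e\,dx)\to0\quad\text{in mean.}
$$
The space $BV$ of the unit cube embeds compactly in $L^1$. Hence, after adding a constant to $v$,
$$
R^{-1}\langle|V-\theta a_Q|\rangle_Q\to0\quad\text{in probability.} \tag{C.4}
$$

*Step 2: Truncation.* By Lemma B2, $\ell\le\sqrt R$ on $\overline Q$ with probability tending to one. Off this event put $\phi^Q=0$. On it, for cells whose closures meet $\overline Q$, put
$$
t_j=(\operatorname{dist}(\hat Y_j,Q^c)-2\sqrt R)_+,
$$
and let $\phi_j^Q$ be $v_j-\theta a_Q(\hat Y_j)$ truncated to $[-t_j,t_j]$. Put $\phi^Q_j=0$ for all other cells. The size and support conditions then hold.

Let $B$ be the union of the unit subcubes of $Q$ that meet the closure of a cell whose value was changed by truncation. Off the event, let $B=Q$. The value $\theta a_Q(\hat Y_j)+\phi_j^Q$ is the median of $v_j$ and two $(1+\theta)$-Lipschitz functions of $\hat Y_j$. Therefore
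$$
\mathcal E\big(\theta a_Q(\hat Y)+\phi^Q;Q\big)\le\mathcal E(v;Q)+C\mu(B).
$$
By Lemma B2 and Cauchy–Schwarz, it remains to show that $|B|/|Q|\to0$ in probability.

Fix $\eta>0$. Cells with $\hat Y_j$ within $\eta R$ of $Q^c$ contribute at most $C\eta|Q|$ to $|B|$. By (C.4), the other changed cells have total volume $o_P(|Q|)$. Their number is also $o_P(|Q|)$, because the expected number of $j$ with $Y_j\in Q$ and $w_j\le s$ is at most $s|Q|$.

Each such cell of diameter at most $K$ meets at most $C_K$ unit cubes. The cells of larger diameter meet an expected fraction at most $C/K$ of the unit cubes, by Lemma B2. Let $K\to\infty$ and $\eta\to0$. ∎

**Lemma C4.** *We have $\theta>0$. Moreover, for each $\epsilon>0$ there is $R$ such that, for all sufficiently small $|\xi|$, uniformly in $n$, there is a random $v^\xi\in\mathcal H$ with*
$$
\mathbf E\,\mathcal E(\iota^*f_\xi-v^\xi)\le3\epsilon|\xi|^{-2},\qquad\mathbf E\|\Lambda(\iota v^\xi-\theta|\xi|^{-2}f_\xi)\|^2\le CR^2|\xi|^{-2}.
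$$

*Proof.* Fix $R$ as in Lemma C3, with $\theta_R\le\theta+\epsilon$. Below, $o(1)$ refers to $\xi\to0$, which forces $n\to\infty$.

Put $F=|\xi|^{-2}f_\xi$ and $e=\xi/|\xi|$. Then $\nabla F=q(x)e$ for a scalar function $q$, with
$$
\int q^2=|\xi|^{-2},\qquad|q|\le Cn^{-1/2}|\xi|^{-1},\qquad|\nabla q|\le Cn^{-1/2}.
$$
The functional
$$
I(v)=2\int f_\xi V-\mathcal E(v)=2\int\nabla F\cdot DV-\mathcal E(v)
$$
is maximized at $\iota^*f_\xi$, and $\max I-I(v)=\mathcal E(\iota^*f_\xi-v)$. Cover all but a fraction $O(R/L)$ of $\mathbb T$ by disjoint cubes of side $R$.

*Upper bound.* By (2.3) and (3.1), for $0<s<1$ a cube $Q$ contributes to $I(v)$ at most
$$
(1-s)^{-1}q(x_Q)^2\,|Q|\,e\cdot\Theta(Q)e+s^{-1}\int_Q|q-q(x_Q)|^2dm.
$$
The uncovered region contributes at most the integral of $q^2\,dm$ over it. Take expectations, let $\xi\to0$, and then let $s\to0$. This yields
$$
|\xi|^2\,\mathbf E\max I\le\theta_R+o(1). \tag{C.5}
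$$

*Positivity.* The choice $v_j=sF(\hat Y_j)$ gives $|\xi|^2\mathbf EI(v)\ge2s-Cs^2-o(1)$, by Lemma B2. Hence $\theta_R\ge1/C$ for every large $R$, and $\theta>0$.

*Lower bound.* Put
$$
v_j=\theta F(\hat Y_j)+\sum_Qq(x_Q)\phi_j^Q.
$$
Then
$$
|V-\theta F|\le Cn^{-1/2}|\xi|^{-1}(R+\ell), \tag{C.6}
$$
so $|\xi|^2\,\mathbf E\int f_\xi V=\theta+o(1)$.

On the facets in $Q$, the vector $v$ differs from $q(x_Q)\{\theta a_Q(\hat Y)+\phi^Q\}$ by $\theta\{F-q(x_Q)a_Q\}(\hat Y)$. The function $F-q(x_Q)a_Q$ has Lipschitz constant at most $Cn^{-1/2}r$ on $B(x_Q,r)$, for every $r$. So the difference has energy at most $Cn^{-1}\int_Q(R+\ell)^2d\mu$ in $Q$. The expected sum of these energies is $O(R^2)$.

The uncovered region contributes $o(|\xi|^{-2})$ to $\mathbf E\mathcal E(v)$. By Lemma C3, therefore, $|\xi|^2\mathbf E\mathcal E(v)\le\theta+\epsilon+o(1)$. It follows that
$$
|\xi|^2\mathbf EI(v)\ge\theta-\epsilon-o(1).
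$$

Let $v^\xi$ be $v$ minus the mean of $V$. The last display and (C.5) give the first assertion. The second follows from (C.6), Lemma B2 and Hölder's inequality. ∎

**Lemma C5.** *There is a bounded function $\varepsilon(\kappa)$, independent of $n$ and tending to zero as $\kappa\to0$, such that for dyadic $\kappa\le1$,*
$$
\big[\Lambda\{\mathcal G-\theta(-\Delta)^{-1}\}\Pi_\kappa\big]_2^2\le\varepsilon(\kappa)\,n\kappa^{d-4}.
$$

*Proof.* Call the operator $A$. Lemma C1(ii) gives $[A]_{s_0}\le Cn_\kappa^{1/s_0}\kappa^{-2}$, and hence the claim with a constant in place of $\varepsilon(\kappa)$.

Fix $\epsilon>0$ and let $\kappa$ be small. Define $B$ on the range of $\Pi_\kappa$ by $Bf_\xi=v^\xi$, with $v^\xi$ from Lemma C4. Then
$$
A=\Lambda\iota(\iota^*\Pi_\kappa-B)+\Lambda\{\iota B-\theta(-\Delta)^{-1}\Pi_\kappa\}.
$$
By Lemma C4, $[\iota^*\Pi_\kappa-B]_2\le C(\epsilon n_\kappa)^{1/2}\kappa^{-1}$. Apply Lemma C1(i) with $s=2$ to the projection onto the range of this operator. Bound the second summand by Lemma C4 and its rank. We obtain
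$$
[A]_1\le C(\sqrt\epsilon+R\kappa)\,n_\kappa\kappa^{-2}.
$$
Since $1<2<s_0$, interpolation gives $[A]_2\le C(\sqrt\epsilon+R\kappa)^{c}\,n_\kappa^{1/2}\kappa^{-2}$ for some $c>0$. Let $\kappa\to0$ and then $\epsilon\to0$. ∎
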